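\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Cor}{\mathrm{Cor}}

\begin{document}

\title{Dimension and hitting time in accessible partially hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a quantitative form of the ergodicity theorem of Pugh--Shub and Burns--Wilkinson. If a volume preserving $C^2$ diffeomorphism is partially hyperbolic, center bunched and accessible, then Lipschitz observables have exponential large deviations and $\ell^p$ summable correlations, and typical orbits become $r$-dense in a time polynomial in $1/r$. If the center is one dimensional, correlations decay polynomially. If it is one dimensional or almost isometric, the hitting time of a small ball satisfies
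\[
\lim_{r\to0}\frac{\log\tau_r(x,x_0)}{-\log r}=\dim M
\]
for every $x_0$ and almost every $x$. Nothing is assumed about mixing rates or Lyapunov exponents.
\end{abstract}

\section{Introduction}

Take an ergodic map $f$ of a metric space, with invariant probability $\mu$, and fix a target $x_0$. Let $\tau_r(x,x_0)$ be the number of iterations after which $x$ first reaches the ball $B(x_0,r)$. A typical orbit spends a fraction $\mu(B(x_0,r))$ of its time in this ball. One therefore guesses that $\tau_r$ is roughly the inverse of this measure, that is
\begin{equation}\label{loglaw}
\lim_{r\to0}\frac{\log\tau_r(x,x_0)}{-\log r}=d_\mu(x_0),
\end{equation}
where $d_\mu$ is the local dimension. This is called the logarithm law.

One inequality in (\ref{loglaw}) is always true \cite{G0}. The other is a statement about the speed of ergodicity. It fails for some rotations \cite{KS}, for some smooth mixing systems \cite{GP}, and for some polynomially mixing skew products \cite{GRS}. Galatolo \cite{G} proved that it holds when correlations of Lipschitz observables decay superpolynomially. Finer laws are known for systems with a Young tower \cite{CC,PeS} or with multiple exponential mixing \cite{DFL}.

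All these positive results start from a rate. For the main class of smooth systems known to be robustly ergodic, no rate has been available. This is the class of volume preserving partially hyperbolic diffeomorphisms which are accessible, meaning that any two points are joined by a path made of stable and unstable arcs. After the work of Brin and Pesin \cite{BP}, Grayson, Pugh and Shub \cite{GPS}, and Pugh and Shub \cite{PS}, Burns and Wilkinson \cite{BW} proved that such a system is ergodic, and even Kolmogorov, if it is center bunched. Accessibility holds on a $C^1$ open and dense set \cite{DW}. When the center is one dimensional, bunching is automatic and accessibility is even $C^\infty$ dense \cite{HHU}. These proofs of ergodicity rest on the Birkhoff and Lebesgue density theorems, and give no estimate.

Rates, often exponential, are known when the center has additional structure. This is the case for many Anosov flows \cite{D1,L,TZ}, for compact group extensions \cite{D2}, and for mostly contracting or mostly expanding centers \cite{D3,AL}. By \cite{Y}, the last case includes one dimensional centers with nonzero exponent. Large deviations follow from \cite{D4,CYZ} when the relevant Gibbs state is known to be unique. To our knowledge, no quantitative result has been derived from accessibility and bunching alone.

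In this paper we show that every accessible center bunched system has exponential large deviations and $\ell^p$ summable correlations (theorem \ref{thmA}). We also show that it has polynomial hitting times, with the exact exponent (\ref{loglaw}) at \emph{every} target when the center is one dimensional or almost isometric (theorem \ref{thmB}). For a one dimensional center we obtain polynomial decay of correlations (theorem \ref{thmC}). Thus all three conclusions hold on an open and dense set of conservative partially hyperbolic systems in dimension three. They also hold for every conservative $C^2$ diffeomorphism which is $C^1$ close to the time one map of a geodesic flow in negative curvature.

The proof is an effective Hopf argument. As in \cite{GPS,PS,BW}, we compare the densities of a measure at two points of a stable leaf by iterating until the points merge. Those papers use dynamically defined neighborhoods called juliennes. We use Gaussian averages instead, and restore their shape after \emph{each} iteration, which makes every error a power of the radius. Accessibility then gives a Harnack inequality, and the classical oscillation argument of elliptic theory turns it into a rate. The linear holonomy in section \ref{sectrans} is the usual one for fiber bunched cocycles (see \cite{ASV}). Thickening an unstable plaque, as we do in section \ref{secmix}, is also a standard device (see \cite{DKR}).

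\section{Accessibility and waiting time}

Throughout, $M$ is a closed connected manifold of dimension $d$, $\mu$ is a probability measure with smooth positive density, and $f$ is a $C^2$ diffeomorphism preserving $\mu$. Balls refer to any fixed smooth Riemannian metric, so that $d_\mu\equiv d$. We write $\sigma(\phi)=\int\phi\,d\sigma$ and
\[
\Cor_n(\phi,\psi)=\mu(\psi\cdot\phi\circ f^n)-\mu(\phi)\mu(\psi).
\]
The norm $\|\phi\|_{\Lip}$ is the sum of $\sup|\phi|$ and the Lipschitz constant. The hitting time and the cover time are
\[
\tau_r(x,x_0)=\min\{n\ge1:f^nx\in B(x_0,r)\},\qquad \tau_r(x)=\sup_{x_0\in M}\tau_r(x,x_0).
\]
In this setting the known results recalled above read as follows.

\begin{theorem}[\cite{G0,G}]\label{known}
For each $x_0$ and almost every $x$,
\[
\liminf_{r\to0}\frac{\log\tau_r(x,x_0)}{-\log r}\ge d .
\]
If correlations of Lipschitz observables decay superpolynomially, the limit exists and equals $d$.
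\end{theorem}

We will replace the assumption on correlations by a geometric one.

\begin{definition}
Let $TM=E^s\oplus E^c\oplus E^u$ be a continuous invariant splitting into nonzero bundles. Given a smooth Riemannian metric, put
\[
\nu(x)=\|Df|_{E^s_x}\|,\qquad \gamma(x)=\|(Df|_{E^c_x})^{-1}\|^{-1},\qquad \Gamma(x)=\|Df|_{E^c_x}\|.
\]
The map $f$ is \emph{partially hyperbolic} if, for some metric, $\nu<\min(1,\gamma)$ everywhere, and the same holds for $f^{-1}$ with $E^u$ in place of $E^s$. It is \emph{center bunched} if moreover $\nu\Gamma<\gamma$, for both $f$ and $f^{-1}$. It is \emph{accessible} if any two points are joined by a path made of finitely many legs, each contained in a leaf of the foliation $W^s$ tangent to $E^s$ or of the foliation $W^u$ tangent to $E^u$.
\end{definition}

The splitting is H\"older continuous with some exponent $\theta\in(0,1)$. Choose $\delta\ge0$ so that
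\begin{equation}\label{delta}
\gamma\ge(\nu/\gamma)^\delta\quad\text{everywhere, for both $f$ and $f^{-1}$.}
\end{equation}
We call the center \emph{almost isometric} if $f$ is center bunched and we can take $\delta\le\theta/(100d)$.

Suppose that $\sup_x\|Df_0^{\pm n}|_{E^c_x}\|$ grows subexponentially. Then every $f$ which is $C^1$ close to $f_0$ has almost isometric center. Indeed, a Lyapunov metric on $E^c$ brings $\gamma$ and $\Gamma$ as close to $1$ as we like without affecting $\nu$, and $\theta$ can be chosen uniformly on a $C^1$ neighborhood of $f_0$. This covers perturbations of time one maps of Anosov flows, of their compact group extensions, and of partially hyperbolic homogeneous maps.

We can now state the results.

\begin{theorem}\label{thmA}
Let $f$ be center bunched and accessible. There are $c,C,m>0$ such that the following hold whenever $\|\phi\|_{\Lip}\le1$ and $t>0$.

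i) For every finite nonempty $S\subset\mathbb Z$,
\[
\mu\Big\{\Big|\frac1{|S|}\sum_{n\in S}\phi\circ f^n-\mu(\phi)\Big|>t\Big\}\le2\exp(-c\,t^m|S|).
\]

ii) If $\psi$ is measurable and $|\psi|\le1$, there are at most $Ct^{-m}$ integers $n$ with $|\Cor_n(\phi,\psi)|>t$. In particular $\sum_n|\Cor_n(\phi,\psi)|^{m+1}<\infty$.
\end{theorem}

\begin{theorem}\label{thmB}
Let $f$ be center bunched and accessible. Put $d_*=d$ if the center is one dimensional or almost isometric, and $d_*=(1+\delta)d$ otherwise.

i) For each $D>d_*$ there is $\beta>0$ such that, for every ball $B$ of small enough radius $r$ and every finite nonempty $S\subset\mathbb Z$,
\[
\mu\Big\{x:\Big|\frac{\#\{n\in S:f^nx\in B\}}{|S|\,\mu(B)}-1\Big|>r^\beta\Big\}\le2\exp(-r^D|S|).
\]

ii) For almost every $x$, $\ \limsup_{r\to0}\log\tau_r(x)/(-\log r)\le d_*$.

\noindent In particular, if $d_*=d$, then for each $x_0$ and almost every $x$
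\[
\lim_{r\to0}\frac{\log\tau_r(x,x_0)}{-\log r}=\lim_{r\to0}\frac{\log\tau_r(x)}{-\log r}=d .
\]
\end{theorem}

\begin{theorem}\label{thmC}
Let $f$ be partially hyperbolic and accessible, with $\dim E^c=1$. There are $C,\beta>0$ such that for all Lipschitz $\phi,\psi$ and all $n\ge1$
\[
|\Cor_n(\phi,\psi)|\le Cn^{-\beta}\|\phi\|_{\Lip}\|\psi\|_{\Lip}.
\]
\end{theorem}

\begin{remark}
For a general center we obtain neither the exponent $d$ nor a rate of mixing valid at every time. The exponent $\beta$ in theorem \ref{thmC} is small, so theorem \ref{thmB} does not follow from it through \cite{G}.

Essential accessibility, which suffices in \cite{BW}, does not suffice here. On $\mathbb T^2\times\mathbb T^2$ let $f(x,y)=(Ax,y+h(x)v)$, where $A$ is hyperbolic, $h$ is smooth and not cohomologous to a constant, and $v$ has Liouville slope. This map is essentially accessible. The first $n$ points of an orbit project into a segment of direction $v$ and length $O(n)$, so the cover time has no polynomial bound.
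\end{remark}

From now on $f$ is center bunched and accessible, and we compute with the metric in the definition. Fix $\kappa<1$ bounding $\nu$, $\nu/\gamma$ and $\nu\Gamma/\gamma$, for both $f$ and $f^{-1}$. We write $E^{su}=E^s\oplus E^u$, and similarly $E^{cs}$ and $E^{cu}$. For a tangent vector $p$ we put $|p|_\infty=\max(|p^s|,|p^c|,|p^u|)$. The maps $F_x=\exp_{fx}^{-1}\circ f\circ\exp_x$ are uniformly $C^2$ near $0$. We use the following standard facts.

\medskip
(F1) The local holonomies of $W^s$ and $W^u$ between uniformly transverse $C^1$ discs are H\"older, and absolutely continuous with Jacobians bounded above and below \cite{BP,PSW,P}.

(F2) For each of the two foliations there is a finite family of foliation boxes such that every ball of some fixed radius $2\rho_0$ lies in one of them. In the exponential chart at a point $z$ of a box, the plaques are graphs over $E^u_z$ (respectively $E^s_z$). The conditional probabilities $\mu_W$ on the plaques $W$ have densities, with respect to leaf volume, whose logarithms are uniformly bounded and uniformly $\theta$-H\"older \cite{BP,P}.

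(F3) For each $x$ there is a $C^1$ graph $\cD_x\subset T_xM$ over a ball of fixed radius in $E^{cs}_x$. It passes through $0$ and has slope at most $1$ for $|\cdot|_\infty$. The map $F_x$ sends a neighborhood of $0$ in $\cD_x$, of fixed size, into $\cD_{fx}$ (\cite[Theorem 5.5]{HPS}, \cite[Proposition 3.1]{BW}).

(F4) For each $\rho>0$ there is $N_0$ such that any two points are joined by a path with $N_0$ legs of length at most $\rho/2$ (see \cite{W}). Indeed, by Baire's theorem the points reached from a given point with a suitable number of such legs contain an open set. The points reached from this open set with $n$ shorter legs form open sets, which exhaust $M$ as $n$ grows.

\medskip
There is $\theta'>0$ such that, for small $p\in\cD_x$,
\begin{equation}\label{plaque}
|F_xp|_\infty\le\Gamma(x)|p|_\infty+C|p|^2,\qquad |p^u|\le C|p|^{1+\theta'}.
\end{equation}
The first inequality holds because on $\cD_{fx}$ the norm is that of the $cs$-component. For the second, the ratio $t(p)=|p^u|/|p|_\infty\le1$ satisfies $t(p)\le\kappa\,t(F_xp)+C|p|$, and we iterate this $c\log(1/|p|)$ times.

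\section{Averages along the leaves}\label{secav}

The theorems will follow from the equidistribution of the measures in the next definition.

\begin{definition}
For $\eta\ge0$, let $\cM(\eta)$ be the set of measures
\[
\sigma=\frac1{|S|}\sum_{n\in S}f^n_*\mu',
\]
where $S\subset\mathbb Z$ is finite and nonempty, and $\mu'$ is a probability measure with $\mu'\le e^{\eta|S|}\mu$.
\end{definition}

The set $\cM(\eta)$ grows with $\eta$, is invariant under $f_*$, and is the same for $f$ and $f^{-1}$. The first lemma says that its elements behave like $\mu$ along both foliations. The proof is an exponential moment estimate of the kind used for martingales.

\begin{lemma}\label{compare}
Let $\sigma\in\cM(\eta)$, $L\ge2$ and $0<t\le1/7$. Let $\psi,\psi':M\to[0,1]$ be $L$-Lipschitz and vanish outside one stable or unstable box. Suppose that $\mu_W(\psi)\le(1+t)\mu_W(\psi')+1/L$ for the plaques $W$ of this box. Then
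\[
\sigma(\psi)\le(1+7t)\sigma(\psi')+\frac{C\eta\log L}{t}+\frac3L .
\]
\end{lemma}

\begin{proof}
By symmetry we may assume that the box is unstable. Put $u=t\psi-t(1+7t)\psi'$. Since $e^u\le1+u+u^2$ and $u^2\le t^2\psi+4t^2\psi'$, the assumption gives $\mu_W(e^u)\le1+2t/L$.

Let $k=\lceil C\log L\rceil$, and let $n_1<\dots<n_p$ have gaps at least $k$. Unstable plaques shrink exponentially in the past, and $u$ is $3tL$-Lipschitz. So if $C$ is large, $H=\sum_{i<p}u\circ f^{n_i-n_p}$ varies by at most $t/L$ on each plaque. As $u=0$ outside the box, $\mu(e^{u+H})\le e^{3t/L}\mu(e^H)$. By invariance of $\mu$ and induction on $p$,
\[
\mu\Big(\exp\sum_{i\le p}u\circ f^{n_i}\Big)\le e^{3tp/L}.
\]
Jensen's inequality for $\mu'$ now gives $\sum_i\mu'(u\circ f^{n_i})\le\eta|S|+3tp/L$. Summing over the residue classes of $S$ modulo $k$, we get $\sigma(u)\le k\eta+3t/L$.
\end{proof}

We will apply this to Gaussian functions, and we first fix some conventions. Put $a=\theta/100$. A constant $K\ge2(1+\delta)$, depending only on $f$, will be fixed in the proof of lemma \ref{transport}. The parameter $\eps>0$ is small, in particular $\eps\le\min(a,\theta')/(10K)$, and $D>0$ is a fixed exponent. The radius $r$ tends to $0$, and $\ell=\log(1/r)$. All estimates hold for small $r$, uniformly in the points and measures involved.

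A \emph{scale} is a number $s\in[r^K,r^{1/K}]$. A quantity is \emph{negligible} if it is $O(e^{-c\ell^2})$. For $u,v\ge0$ we write
\[
u\ll v\ \text{ if }\ u\le r^\beta v,\qquad\qquad u\approx v\ \text{ if }\ \Big|\log\frac{1+u}{1+v}\Big|\le r^\beta,
\]
for some $\beta>0$ depending only on $f$, $\eps$ and $D$. The relation $\approx$ is preserved by averaging, and under chaining the errors add. So a chain of $O(\ell)$ such relations with a common $\beta$ is again such a relation. We will only average quantities bounded by powers of $1/r$, so events of negligible probability can be discarded. In particular we may assume that standard Gaussian vectors have length at most $\ell$.

Let $\Sigma$ be a positive definite covariance on $T_zM$. Put $|v|_\Sigma=|\Sigma^{-1/2}v|$, and $A_*\Sigma=A\Sigma A^*$ for a linear map $A$. Let $g_\Sigma$ be the centered Gaussian density with respect to the volume element of $\mu$ at $z$. Fix a Lipschitz cutoff $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\rho_0/2]$ and to $0$ beyond $\rho_0$. For $p\in T_zM$ put
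\[
G_{z,\Sigma,p}(y)=\chi(\dist(z,y))\,g_\Sigma(\exp_z^{-1}y-p),\qquad G_{z,\Sigma}=G_{z,\Sigma,0}.
\]
If $w$ is a centered Gaussian vector with covariance $\Sigma'$, possibly degenerate, then
\begin{equation}\label{conv}
G_{z,\Sigma+\Sigma'}=\E\,G_{z,\Sigma,w}.
\end{equation}
If $\max g_\Sigma\le r^{-C}$ and $|v-v'|_\Sigma\le t\le1$, then
\begin{equation}\label{gauss}
g_\Sigma(v')\le e^{2t\ell}g_\Sigma(v)+\text{negligible},
\end{equation}
as one sees by distinguishing whether or not $|v'|_\Sigma\le\ell$. Given covariances $Q$ on $E^c_z$ and $P$ on $E^{su}_z$, we denote by $Q\oplus P$ the covariance of the sum of two independent vectors with these covariances.

\begin{lemma}\label{local}
Let $s$ be a scale, $s^{2+4a}\le\Sigma\le s^{2-4a}$ and $|p|,|p'|\le s^{1-3a}$. In each of the following pairs, each member is at most $1+s^{\theta/2}$ times the other, plus a negligible term.

a) The functions $G_{z,\Sigma}$ and $G_{fz,Df_*\Sigma}\circ f$.

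b) The functions $G_{z,\Sigma_z,p}$ and $G_{z',\Sigma_{z'}}$. Here $z'=\exp_zp$, and $\Sigma_y=s^2I\oplus\bar s^2I$ for a fixed $\bar s\in[s,s^{1-a}]$.

c) The numbers $\mu_W(G_{z,\Sigma,p})$ and $\mu_W(G_{z,\Sigma,p'})$. Here $p-p'\in E^u_z$, and $W$ is a plaque of an unstable box containing $B(z,2\rho_0)$. The same holds with $E^s_z$ and stable plaques.
\end{lemma}

\begin{proof}
We work in the chart $\exp_z$. All these functions are negligible outside the ball of radius $R=s^{1-4a}$. A vector of length $O(R^{1+\theta})$ has $\Sigma$-norm $O(s^{\theta-10a})$. By (\ref{gauss}), such displacements are allowed, and so are factors $1+O(R^\theta)$.

For a), $Df$ preserves the volume elements and $Df^{-1}F_zv=v+O(R^2)$.

For b), H\"older continuity of the splitting gives a linear map $A:T_zM\to T_{z'}M$ which is $O(R^\theta)$-close to $D_p\exp_z$ and sends $E^c_z$, $E^{su}_z$ isometrically onto $E^c_{z'}$, $E^{su}_{z'}$. Then $\Sigma_{z'}=A_*\Sigma_z$, the determinant of $A$ is $1+O(R^\theta)$, and $A^{-1}\exp_{z'}^{-1}\exp_zv=v-p+O(R^{1+\theta})$.

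For c), suppose that $W$ meets the ball. Over the ball of radius $CR$ in $E^u_z$ it is the graph of a map $h$ with $|Dh|\le CR^\theta$. So $h=h(0)+O(R^{1+\theta})$. By (F2), $\mu_W$ projects there to a measure with density $c_W(1+O(R^\theta))$, where $c_W$ is bounded. Up to the allowed errors, $\mu_W(G_{z,\Sigma,p})$ therefore equals
\[
c_W\int_{E^u_z}g_\Sigma(v+h(0)-p)\,dv .
\]
This does not change when $p$ is replaced by $p'$.
\end{proof}

Evaluating b) at $z$ shows that $G_{z',\Sigma_{z'}}(z)$ and $G_{z,\Sigma_z}(z')$ agree up to the same errors. Hence for every $y$
\begin{equation}\label{kernel}
\int G_{z,\Sigma_z}(y)\,d\mu(z)=1+O(s^{\theta/2}),
\end{equation}
and the integrand is negligible when $\dist(y,z)>\ell\bar s$.

Now let $\sigma\in\cM(r^D)$, and let $\Sigma,p,p'$ be as in c). Apply lemma \ref{compare} to the two Gaussians divided by $\max g_\Sigma$, with $t=r^\eps/7$ and $L=\exp(\ell^{3/2})$. We obtain
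\begin{equation}\label{slide}
\sigma(G_{z,\Sigma,p})\le(1+r^\eps)\,\sigma(G_{z,\Sigma,p'})+r^{D-2\eps}\max g_\Sigma .
\end{equation}
The last term is smaller for Gaussians which are wider in the directions of $E^{su}$. For this reason we use the covariances $\Sigma_z(s)=s^2I\oplus s^{2-2a}I$, and we measure the density of $\sigma$ by
\[
U_\sigma(z,s)=\sigma(G_{z,\Sigma_z(s)}).
\]
More generally, if $Q$ is a covariance on $E^c_z$ with least eigenvalue $s^2$, we put
\[
V_\sigma(z,Q)=\sigma(G_{z,Q\oplus s^{2-2a}I}).
\]
Thus $U_\sigma(z,s)=V_\sigma(z,s^2I)$.

\begin{definition}
A point $z$ is \emph{good} for $(\sigma,s)$ if
\begin{equation}\label{good}
\sigma(G_{z,\Sigma,p})\le(1+r^\eps)\,\sigma(G_{z,\Sigma,p'})+r^\eps
\end{equation}
whenever $r^{2\eps}\Sigma_z(s)\le\Sigma\le r^{-2\eps}\Sigma_z(s)$, the vectors $p,p'$ have $\Sigma_z(s)$-norm at most $r^{-\eps}$, and $p-p'\in E^s_z\cup E^u_z$. We denote by $\cB(\sigma)$ the set of points $x$ such that, for some scale $s$, the open ball $B(x,r^{-\eps}s)$ contains a point which is not good for $(\sigma,s)$.
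\end{definition}

\begin{lemma}\label{goodlemma}
Let $\sigma\in\cM(r^D)$.

i) If $s^{d-2a}\ge r^{D-(d+4)\eps}$, then every point is good for $(\sigma,s)$.

ii) $\mu(\cB(\sigma))\le r^{D-5d\eps}$.
\end{lemma}

\begin{proof}
The covariances and vectors in the definition satisfy the assumptions of lemma \ref{local}. Moreover $\max g_\Sigma\le Cr^{-d\eps}/v(s)$, where $v(s)=s^{d-a\dim E^{su}}\ge s^{d-2a}$. So i) follows from (\ref{slide}).

For ii), choose for each $x\in\cB(\sigma)$ a scale $s$ and a pair of Gaussians $\psi_x,\psi'_x$ which violate (\ref{good}) at a point of $B(x,r^{-\eps}s)$. One choice serves an open set of points $x$, so we can make the choice measurable. Split $\cB(\sigma)$ into $O(\ell)$ sets, according to the dyadic size of $s$, the foliation, and the box. Let $\cB'$ be one of them, and put
\[
\Psi=\int_{\cB'}\psi_x\,d\mu(x),\qquad\Psi'=\int_{\cB'}\psi'_x\,d\mu(x).
\]
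Then $\sigma(\Psi)\ge(1+r^\eps)\sigma(\Psi')+r^\eps\mu(\cB')$.

Fix $y\in M$. The values $\psi_x(y)$ and $\psi'_x(y)$ are negligible unless $\exp_y^{-1}x$ has $\Sigma_y(s)$-norm at most $C\ell r^{-\eps}$. Here we use that the splitting turns by $O(s^{(1-2a)\theta})$ over the distances involved. These points $x$ have measure at most $C\ell^dr^{-d\eps}v(s)$. Hence $\Psi,\Psi'\le r^{-3d\eps}$.

The inequality in lemma \ref{local} c) can be integrated over $x$. So lemma \ref{compare} applies to $r^{3d\eps}\Psi$ and $r^{3d\eps}\Psi'$, with $t$ and $L$ as before. It gives $r^\eps\mu(\cB')\le r^{D-2\eps-3d\eps}$. Summing over the $O(\ell)$ sets proves ii), since $d\ge3$.
\end{proof}

At a good point only the center part of a Gaussian matters. This gives three rules, which are all that the next section uses.

\begin{lemma}\label{rules}
Let $\sigma$ be a probability measure and $s$ a scale.

i) If $z$ is good for $(\sigma,s)$, $b\in E^{su}_z$, $|b|\le s^{1-a}$ and $|e|\ll s$, then
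\[
U_\sigma(\exp_z(b+e),s)\approx U_\sigma(z,s).
\]
If $b=0$, this holds at every point $z$.

ii) If $z$ is good for $(\sigma,s)$ and $s^2\le Q\le r^{-\eps/2}s^2$, then
\[
V_\sigma(z,Q)\approx\E\,U_\sigma(\exp_zw,s),
\]
where $w$ is a centered Gaussian vector in $E^c_z$ with covariance $Q-s^2I$.

iii) If $fz$ is good for $(f_*\sigma,s)$ and $r^{\eps/2}s^2\le Q\le r^{-\eps/2}s^2$, then
\[
V_\sigma(z,Q)\approx V_{f_*\sigma}(fz,Df_*Q).
\]
\end{lemma}

\begin{proof}
For i), lemma \ref{local} b) replaces the left side by $\sigma(G_{z,\Sigma_z(s),b+e})$. We remove $e$ by (\ref{gauss}), and then the two components of $b$ by (\ref{good}).

Next, let $z$ be good for $(\sigma,s)$. Suppose that $Q/s^2$, $P/s^{2-2a}$ and $P'/s^{2-2a}$ lie between $r^\eps$ and $r^{-\eps}$. By (\ref{conv}) and two applications of (\ref{good}),
\begin{equation}\label{reshape}
\sigma(G_{z,Q\oplus P})\approx\sigma(G_{z,Q\oplus(P+P')})\approx\sigma(G_{z,Q\oplus P'}).
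\end{equation}
For ii), use (\ref{reshape}) to change the $su$-covariance to $s^{2-2a}I$, and then apply (\ref{conv}) and lemma \ref{local} b). For iii), note that $Df_*(Q\oplus P)=Df_*Q\oplus Df_*P$. Apply lemma \ref{local} a), and then (\ref{reshape}) at $fz$.
\end{proof}

\section{Transport along stable and unstable leaves}\label{sectrans}

The following lemma is the heart of the paper. It says that the density of $\sigma$ at scale $r$ is the same at two points of a leaf, up to a bounded linear change in the center direction. The distance between the points may be of order one.

\begin{lemma}\label{transport}
There is $\rho>0$, depending only on $f$, with the following property. Fix $\Lambda\ge1$. Let $x,y$ lie on the same stable or unstable leaf, at leaf distance at most $\rho$. Assume one of the following.

(G1) Every point is good for $(f^j_*\sigma,s)$, for all $j\in\mathbb Z$ and all scales $s\ge r^{(1+\delta)(1+\eps)}$.

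(G2) $\dim E^c=1$, and $f^jx,f^jy\notin\cB(f^j_*\sigma)$ for $|j|\le K\ell$.

\noindent Then for each covariance $Q$ on $E^c_x$ with $\Lambda^{-1}\le Q\le\Lambda$ there is a covariance $Q'$ on $E^c_y$ with $(8\Lambda)^{-1}\le Q'\le8\Lambda$ and
\[
V_\sigma(x,r^2Q)\approx V_\sigma(y,r^2Q').
\]
\end{lemma}

\begin{proof}
Replacing $f$ by $f^{-1}$ if necessary, we assume that the leaf is stable. In this proof $x_j=f^jx$, $y_j=f^jy$ and $F_j=F_{x_j}$. We write $U_j,V_j$ for the functions associated with $f^j_*\sigma$. Let $\nu_j,\gamma_j,\Gamma_j$ be the products of $\nu,\gamma,\Gamma$ over the first $j$ points of the orbit of $x$. Put $q_j=\exp_{x_j}^{-1}y_j$. By H\"older continuity of $\nu$ and contraction along the leaf, $|q_j|\le C\rho\nu_j$.

\emph{Step 1: times and scales.} Let $C_0\ge2$ bound $\|Df^{\pm1}\|$, and put $k=\lfloor\eps\ell/(20\log C_0)\rfloor$. Then $C_0^k\le r^{-\eps/20}$ and $r^{\eps/20}\le\kappa^k\ll1$. Define
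\[
s_j=\frac r{2\Lambda}\,\gamma_j\Big(1-\frac1\ell\Big)^j,\qquad R_j=(j+1)\,\ell^2\,r\,\Gamma_j .
\]
Let $n$ be the first integer with $\nu_n\le\kappa^{k/2}s_n$. Then $n>k$. Since $\nu/\gamma\le\kappa$, we have $n\le K\ell$ if $K$ is large enough in terms of $f$.

For $j\le n$, the number $s_j$ is therefore comparable to $r\gamma_j$, and $\nu_j/\gamma_j\ge c\kappa^{k/2}r$. By (\ref{delta}) this gives $s_j\ge r^{(1+\delta)(1+\eps)}$. By bunching it also gives $r\Gamma_j\le C\kappa^{j-k/2}$. We use this last bound for $j>\ell/(2\log C_0)$, and the bound $r\Gamma_j\le r^{1/2}$ for smaller $j$. If $K$ is large enough in terms of $f$, we get
\[
s_j\le R_j\le r^{1/K}\qquad(j\le n).
\]
This fixes $K$. Bunching further gives the key estimate
\begin{equation}\label{key}
|q_j|\,R_j\le C\ell^3\,\frac{\nu_j\Gamma_j}{\gamma_j}\,s_j\le C\ell^3\kappa^ks_j\ll s_j\qquad(k\le j\le n).
\end{equation}

We will apply lemma \ref{rules} only at points within $CR_j$ of $x_j$ or $y_j$, for the pair $(f^j_*\sigma,s_j)$. These points are good. This is clear under (G1). Under (G2) we have $\Gamma=\gamma$, so $CR_j<r^{-\eps}s_j$.

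\emph{Step 2: from time $k$ to time $n$.} Put $u_j(v)=U_j(\exp_{x_j}v,s_j)$. Let $k\le j\le n$, and let $v$ be within $CR_j$ of $0$ or of $q_j$. Then $|v|\ll1$. So, in the chart at $x_j$, the bundles and the derivative of $f$ at $v$ differ from those at $0$ by $O(|v|^\theta)\ll1$. By rule i),
\begin{equation}\label{move}
u_j(v+b+e)\approx u_j(v)\qquad\text{if }b\in E^u_{x_j},\ |b|\le C\ell s_j,\ |e|\ll s_j .
\end{equation}

For $j<n$ let $A_j=Df|_{E^c_{x_j}}$. Let $w_j$ be a centered Gaussian vector in $E^c_{x_{j+1}}$ with covariance $s_j^2A_jA_j^*-s_{j+1}^2I$. We claim that
\begin{equation}\label{step}
u_j(v)\approx\E\,u_{j+1}(F_jv+w_j).
\end{equation}
Indeed, let $z=\exp_{x_j}v$ and $A=Df|_{E^c_z}$. The factor $1-1/\ell$ ensures that $s_j^2AA^*\ge s_{j+1}^2I$. By rules iii) and ii),
\[
u_j(v)\approx\E\,U_{j+1}(\exp_{fz}w',s_{j+1}),
\]
where $w'$ has covariance $s_j^2AA^*-s_{j+1}^2I$. In the chart at $x_{j+1}$, the covariances of $w'$ and $w_j$ differ by $O(s_j^2|v|^\theta)$. Their square roots then differ by $O(s_j|v|^{\theta/2})$. So the two vectors can be coupled at a distance $\ll s_{j+1}$, and rule i) gives (\ref{step}).

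Let $\cD_j=\{p\in\cD_{x_j}:|p|_\infty\le R_j\}$. We show, by downward induction on $j$, that
\begin{equation}\label{ind}
u_j(p)\approx u_j(p+q_j)\qquad\text{for all }p\in\cD_j .
\end{equation}
For $j=n$ this follows from (\ref{move}), because $|q_n|\ll s_n$.

Let $k\le j<n$ and $p\in\cD_j$. Apply (\ref{step}) to $p$ and to $p+q_j$, with the same vector $w_j$, of length at most $C\ell s_{j+1}$. Since $F_j$ is $C^2$, with $F_j0=0$ and $F_jq_j=q_{j+1}$,
\[
F_j(p+q_j)=F_jp+q_{j+1}+O(|p|\,|q_j|).
\]
By (\ref{key}) the error is $\ll s_{j+1}$. Let $\bar p$ be the point of $\cD_{x_{j+1}}$ with the same $cs$-component as $F_jp+w_j$. As $F_jp\in\cD_{x_{j+1}}$, the point $\bar p$ differs from $F_jp+w_j$ by a vector in $E^u_{x_{j+1}}$ of length at most $C\ell s_{j+1}$. By (\ref{plaque}),
\[
|\bar p|_\infty\le\Gamma(x_j)R_j+CR_j^2+C\ell s_{j+1}\le R_{j+1},
\]
so $\bar p\in\cD_{j+1}$. Now (\ref{move}) and the induction hypothesis give
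\[
u_{j+1}(F_jp+w_j)\approx u_{j+1}(\bar p)\approx u_{j+1}(\bar p+q_{j+1})\approx u_{j+1}(F_j(p+q_j)+w_j).
\]
Averaging over $w_j$ proves (\ref{ind}) for $j$. Each step adds to the error a fixed positive power of $r$, and there are $O(\ell)$ steps. So (\ref{ind}) holds for $j=k$.

\emph{Step 3: from time $0$ to time $k$.} Let $J_j=D_{q_j}\exp_{x_j}$. Let $\pi_j:E^c_{x_j}\to E^c_{y_j}$ be $J_j$ followed by the projection along $E^{su}_{y_j}$. It is $O(\rho^\theta)$-close to an isometry. We have $Df_{y_j}J_j=J_{j+1}DF_j(q_j)$ and $Df_{x_j}=DF_j(0)$, and the projections commute with $Df$. Therefore
\[
\pi_{j+1}Df_{x_j}-Df_{y_j}\pi_j=O(|q_j|)\quad\text{on }E^c_{x_j}.
\]
It follows that the maps $H_j=(Df^j_y)^{-1}\pi_jDf^j_x:E^c_x\to E^c_y$ satisfy
\[
\|H_j^{-1}H_{j+1}-I\|\le C|q_j|\Gamma_j/\gamma_j\le C\rho\kappa^j .
\]
If $\rho$ is small in terms of $f$, this gives $\|H_k^{\pm1}\|\le2$.

Put $Q_k=r^2(Df^k_x)_*Q$. Then $4s_k^2\le Q_k\le Cr^{-\eps/5}s_k^2$. Since $C_0^k\le r^{-\eps/20}$, rule iii) applies at each of the first $k$ steps. Together with rule ii) it gives
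\[
V_0(x,r^2Q)\approx V_k(x_k,Q_k)\approx\E\,u_k(w),
\]
where $w\in E^c_{x_k}$ has covariance $Q_k-s_k^2I$ and length at most $C\ell r\Gamma_k$. By (\ref{plaque}), $w$ is within $C|w|^{1+\theta'}\ll s_k$ of a point of $\cD_k$. So (\ref{move}) and (\ref{ind}) give $u_k(w)\approx u_k(q_k+w)$.

Now $\exp_{x_k}(q_k+w)=\exp_{y_k}(J_kw+O(|w|^2))$. Seen from $z=\exp_{y_k}(\pi_kw)$, this point is displaced by a vector in $E^{su}_z$ of length $O(|w|)\le s_k^{1-a}$, plus an error $O(|w|^{1+\theta})\ll s_k$. By rules i) and ii),
\[
\E\,u_k(q_k+w)\approx\E\,U_k(\exp_{y_k}\pi_kw,s_k)\approx V_k(y_k,Q_k'),
\]
where $Q'_k=(\pi_k)_*(Q_k-s_k^2I)+s_k^2I$. This covariance is within a factor $2$ of $(\pi_k)_*Q_k$. Define $Q'$ by $Q_k'=r^2(Df^k_y)_*Q'$. Then $Q'$ is within a factor $2$ of $(H_k)_*Q$, so it has the required bounds. Finally, $k$ applications of rule iii) give $V_k(y_k,Q'_k)\approx V_0(y,r^2Q')$.
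\end{proof}

\section{Equidistribution and hitting time}

We now bring in accessibility. Let $\rho$ be as in lemma \ref{transport} and $N_0$ as in (F4). Consider the following property of an exponent $D$.

\medskip
$P(D)$: there is $\beta>0$ such that $|U_\sigma(x,r)-1|\le r^\beta$ for all small $r$, all $\sigma\in\cM(r^D)$ and all $x\in M$.

\begin{proposition}\label{harnack}
$P(D)$ holds for every $D>(1+\delta)(d-2a)$.
\end{proposition}

\begin{proof}
Let $\sigma\in\cM(r^D)$ and $t\in[r^{1+\eps},r]$, so that $\sigma\in\cM(t^{D/(1+\eps)})$. If $\eps$ is small, lemma \ref{goodlemma} i) shows that (G1) holds with $t$ as the radius. Put $\Lambda=8^{N_0}$, and apply lemma \ref{transport} along a path. For all $x,y\in M$ we get a covariance $Q$ with $\Lambda^{-1}\le Q\le\Lambda$ and
\begin{equation}\label{xy}
U_\sigma(x,t)\approx V_\sigma(y,t^2Q).
\end{equation}

Let $\lambda=(2\Lambda)^{-1/2}$. The Gaussian defining $U_\sigma(y,\lambda t)$ is at most a constant times the one defining $V_\sigma(y,t^2Q)$. Hence $U_\sigma(y,\lambda t)\le C(1+U_\sigma(x,t))$. Integrating in $x$ and using (\ref{kernel}), we get $U_\sigma(y,\lambda t)\le C$ for every $y$.

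Now fix $y$. By (\ref{xy}), rule ii) and this bound,
\[
U_\sigma(x,t)=\E\,U_\sigma(\exp_y(tw_x),\lambda t)+O(r^\beta),
\]
where $w_x$ is a centered Gaussian vector in $E^c_y$ with covariance between $\lambda^2$ and $\Lambda$. The laws of the vectors $w_x$ have a common component of mass $c>0$. So the oscillation $\omega(t)$ of $U_\sigma(\cdot,t)$ over $M$ satisfies
\[
\omega(t)\le(1-c)\,\omega(\lambda t)+Cr^\beta .
\]
Start from $t=r$ and iterate $\lfloor\eps\ell/\log(1/\lambda)\rfloor$ times. The oscillation at the last scale is bounded, so $\omega(r)\ll1$. By (\ref{kernel}), the mean of $U_\sigma(\cdot,r)$ is $1+O(r^{\theta/2})$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmA}]
By (\ref{kernel}), $\mu(\phi\,U_\sigma(\cdot,r))=\sigma(\phi)+O(r^{\theta/2}\|\phi\|_{\Lip})$. Apply proposition \ref{harnack} with a fixed $D$ and $r=\eta^{1/D}$. We get $\alpha\in(0,1)$ such that
\begin{equation}\label{main}
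|\sigma(\phi)-\mu(\phi)|\le C\eta^\alpha\|\phi\|_{\Lip}\qquad\text{for all }\sigma\in\cM(\eta).
\end{equation}
This is trivial when $\eta$ is not small, and the case $\eta=0$ follows by monotonicity. Put $m=1/\alpha$.

For i), let $Z$ be the set where the average exceeds $\mu(\phi)+t$, and suppose that $\mu(Z)>0$. Take for $\mu'$ the normalized restriction of $\mu$ to $Z$. Then (\ref{main}) gives
\[
t\le C\big(|S|^{-1}\log(1/\mu(Z))\big)^\alpha,
\]
which is the required bound. Apply the same argument to $-\phi$.

For ii), take $\mu'=(1+\frac12(\psi-\mu(\psi)))\mu\le2\mu$. If $\Cor_n(\phi,\psi)>t$ for all $n$ in a finite set $S$, then (\ref{main}) gives $t\le C|S|^{-\alpha}$. Again apply the same argument to $-\phi$.
\end{proof}

If the center is almost isometric, then $(1+\delta)(d-2a)<d$, and proposition \ref{harnack} already reaches the optimal exponent. For a one dimensional center there may be a loss, caused by orbits which contract the center. The next proof turns such orbits to our advantage. Run in the right direction of time, they enlarge the scale. They need only be reached approximately, so we can reach them through good points.

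\begin{proposition}\label{oned}
Let $\dim E^c=1$. For a suitable choice of the metric, $P(D)$ holds for every $D>d$.
\end{proposition}

\begin{proof}
Let $\varphi=\log\gamma$ and $\varphi_n=\sum_{j<n}\varphi\circ f^j$. If $\varphi$ has zero integral for every invariant probability, then $\varphi_n/n\to0$ uniformly. The center is then almost isometric for a suitable metric, and proposition \ref{harnack} applies.

Otherwise, after replacing $f$ by $f^{-1}$ if necessary, some invariant probability gives $\varphi$ a positive integral $\lambda$. So for each $n$ there is a point $o_n$ with $\varphi_n(o_n)\ge\lambda n$. We will find $\zeta>0$, depending only on $f$, such that $P(D/(1-\zeta))$ implies $P(D)$ for every $D>d$. The statement then follows from proposition \ref{harnack} in finitely many steps.

Let $\sigma\in\cM(r^D)$, $x\in M$ and $n=\lceil\zeta_1\ell\rceil$, with $\zeta_1>0$ to be chosen. Join $x=z_0$ to $o_n=z_{N_0}$ by a path as in (F4), with vertices $z_i$. For each leg there is a map $\Phi_i$, defined on a ball of fixed radius about $z_{i-1}$, which moves each point along its leaf by at most $\rho$ and sends $z_{i-1}$ to $z_i$. For a stable leg, say, work in the chart at $z_{i-1}$, and let $v_i$ be the $E^s$-coordinate of $z_i$. Map each slice $v+E^{cu}$ to the slice $v+v_i+E^{cu}$ by stable holonomy. By (F1) and Fubini's theorem, the maps $\Phi_i$ are uniformly H\"older and $\mu(\Phi_i^{-1}Z)\le C\mu(Z)$ for all measurable $Z$.

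By lemma \ref{goodlemma} ii), the set
\[
\cB^*=\bigcup_{|j|\le K\ell}f^{-j}\cB(f^j_*\sigma)
\]
has measure at most $C\ell r^{D-5d\eps}$. This is $\ll r^{d(1+\eps)}$ if $\eps$ is small. So there is $z_0'\in B(x,r^{1+\eps})$ such that $z_0'$ and all the points $z_i'=\Phi_i(z'_{i-1})$ lie outside $\cB^*$. Put $z=z'_{N_0}$. By rule i) and lemma \ref{transport} under (G2),
\[
U_\sigma(x,r)\approx U_\sigma(z_0',r)\approx U_\sigma(z,r_1),
\]
with $r_1$ comparable to $r$.

We have $\dist(z,o_n)\le r^{c}$, where $c>0$ depends only on $f$. Choose $\zeta_1$ so small, in terms of $f$, that $n\le K\ell$ and $C_0^n\le\min(r^{-c/2},r^{-1/4})$, where $C_0$ bounds $\|Df^{\pm1}\|$. Then $\varphi_n(z)\ge\lambda n-1$. Since $z\notin\cB^*$, we can apply rule iii) $n$ times, and we get
\[
U_\sigma(z,r_1)\approx U_{f^n_*\sigma}(f^nz,r'),\qquad r'=r_1e^{\varphi_n(z)}\in[r^{1-\zeta},r^{1/2}],
\]
with $\zeta=\lambda\zeta_1/2$. Now $f^n_*\sigma\in\cM(r^D)\subset\cM(r'^{\,D/(1-\zeta)})$. So $P(D/(1-\zeta))$ gives $U_\sigma(x,r)\approx1$.
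\end{proof}

\begin{proof}[Proof of theorem \ref{thmB}]
By propositions \ref{harnack} and \ref{oned}, $P(D)$ holds for every $D>d_*$. Let $D>d_*$ and $\sigma\in\cM(r^D)$. Choose $\xi>0$ with $D'=D/(1+\xi)>d_*$, and put $s=r^{1+\xi}$, so that $\sigma\in\cM(s^{D'})$. We use section \ref{secav} with $s$ as the radius and $2\eps<D'-d$.

Let $\Sigma_z=s^2I\oplus s^2I$. By (\ref{conv}), $U_\sigma(z,s)$ is the average of $\sigma(G_{z,\Sigma_z,w})$ over a Gaussian vector $w\in E^{su}_z$ of length at most $\ell s^{1-a}$. Since $\max g_{\Sigma_z}\le Cs^{-d}$, inequality (\ref{slide}) and $P(D')$ give
\[
\sigma(G_{z,\Sigma_z})\approx U_\sigma(z,s)\approx1\qquad\text{for every }z.
\]
Let $B=B(x_0,r)$. Integrate this over $z\in B(x_0,r\pm\ell^2s)$ and use (\ref{kernel}). The measures of these two balls are $\mu(B)(1+O(\ell^2r^\xi))$. So there is $\beta>0$ such that
\begin{equation}\label{ball}
|\sigma(B)/\mu(B)-1|\le r^\beta\qquad\text{for all }\sigma\in\cM(r^D).
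\end{equation}

Let $Z$ be the set of points whose frequency of visits to $B$, at the times in $S$, exceeds $(1+r^\beta)\mu(B)$. If $\mu(Z)\ge\exp(-r^D|S|)$, the normalized restriction of $\mu$ to $Z$ defines an element of $\cM(r^D)$ which violates (\ref{ball}). The same applies to frequencies below $(1-r^\beta)\mu(B)$. This proves i).

For ii), let $D_1>D>d_*$ and $r=2^{-k}$. Apply i), with $S=\{1,\dots,\lfloor r^{-D_1}\rfloor\}$, to the $O(r^{-d})$ balls of radius $r$ centered on an $r$-net. We get
\[
\mu\{x:\tau_{2r}(x)>r^{-D_1}\}\le Cr^{-d}\exp(-\tfrac12r^{D-D_1}),
\]
which is summable in $k$. The Borel--Cantelli lemma and the monotonicity of $\tau_r$ give ii). The last assertion follows from ii), the inequality $\tau_r(x,x_0)\le\tau_r(x)$, and the lower bound in theorem \ref{known}.
\end{proof}

\section{Decay of correlations}\label{secmix}

Inequality (\ref{main}) allows initial densities as large as $e^{o(n)}$ over $n$ iterations. When the center is one dimensional, this is enough to treat a single unstable plaque.

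\medskip
\begin{proof}[Proof of theorem \ref{thmC}]
Center bunching is automatic. Let $\varphi$ and $\varphi_j$ be as in proposition \ref{oned}. Replacing $f$ by $f^{-1}$ if necessary, we may assume that $\mu(\varphi)\le0$.

The function $\varphi$ is H\"older, so it is within $t$ of a Lipschitz function of norm $O(t^{1-1/\theta})$. Theorem \ref{thmA} then gives $\mu\{\varphi_j>3tj\}\le2\exp(-ct^{m/\theta}j)$. Take $3t=n^{b-1}$, with $b<1$ close to $1$. We see that
\[
Y=\{x:\varphi_j(x)\le n^b\text{ for all }j\le n\}\quad\text{satisfies}\quad\mu(Y^c)\le C/n ,
\]
since only the times $j\ge cn^b$ need to be considered.

Put $\varrho=n^{-1/\theta}$, and let $B_n(x,\varrho)$ be the set of points whose orbit stays within $\varrho$ of that of $x$ at times $0,\dots,n$. The Jacobian $J(x)=|\det Df^n|_{E^u_x}|$ varies by a bounded factor on $B_n(x,C\varrho)$. We claim that
\begin{equation}\label{vol}
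\mu(B_n(x,\varrho))\ge\frac{c\varrho^de^{-dn^b}}{J(x)}\quad(x\in Y),\qquad\mu_W(B_n(x,2\varrho))\le\frac C{J(x)}\quad(x\in W),
\end{equation}
where $W$ is any unstable plaque.

For the first bound, let $p\in\cD_x$ have $|p|\le c\varrho e^{-n^b}$, and put $z=\exp_xp$. By (\ref{plaque}) and $n\varrho\le1$, we have $z\in B_n(x,\varrho/2)$. So $B_n(x,\varrho)$ contains the $f^n$-preimage of the unstable disc of radius $\varrho/2$ about $f^nz$. This preimage has leaf volume at least $c\varrho^{\dim E^u}/J(x)$. Integrate over $p$, using (F1). For the second bound, the points of $W\cap B_n(x,2\varrho)$ stay close to the orbit of $x$ also in the leaf distance, by induction on time. So $f^n$ maps them into an unstable disc of radius $C\varrho$.

Let $\mu(\phi)=0$ and $\|\phi\|_{\Lip}\le1$. Let $\lambda$ be a probability measure on a plaque $W$, with $\lambda\le2\mu_W$. Suppose first that $\lambda(Y)\ge1/2$, and define
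\[
\mu'=\frac1{\lambda(Y)}\int_Y\frac{\mu|_{B_n(x,\varrho)}}{\mu(B_n(x,\varrho))}\,d\lambda(x).
\]
The points $x\in W$ whose set $B_n(x,\varrho)$ contains a given point all lie in a single set $B_n(x_1,2\varrho)$ with $x_1\in W$. So (\ref{vol}) gives $\mu'\le e^{Cn^b}\mu$. Also, for $k\le n$,
\[
|\lambda(\phi\circ f^k)-\mu'(\phi\circ f^k)|\le\varrho+2\lambda(Y^c).
\]
Apply (\ref{main}) to the set $S$ of those $k\in\{1,\dots,n\}$ for which $\mu'(\phi\circ f^k)$ has a given sign. The sum of $|\mu'(\phi\circ f^k)|$ over $S$ is at most $C|S|^{1-\alpha}n^{b\alpha}$. With $\beta=\alpha(1-b)$, we conclude that
\begin{equation}\label{leaf}
\frac1n\sum_{k=1}^n|\lambda(\phi\circ f^k)|\le Cn^{-\beta}+4\mu_W(Y^c).
\end{equation}
This is trivially true if $\lambda(Y)<1/2$. If $h$ is an indicator function, we can apply (\ref{leaf}) to $\mu_W$ and to the normalization of $(1+h)\mu_W$. So it also holds for $h\mu_W$, with larger constants.

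Finally, let $\|\psi\|_{\Lip}\le1$, $N\ge2n$ and $k\le n$. Then
\[
\Cor_N(\phi,\psi)=\mu(\psi\circ f^{k-N}\cdot\phi\circ f^k),
\]
and $\psi\circ f^{k-N}$ varies by $O(\kappa^n)$ on each unstable plaque. Partition $M$ into finitely many measurable sets, each contained in an unstable box, and let $h_i$ be their indicator functions. Then
\[
|\Cor_N(\phi,\psi)|\le C\kappa^n+\sum_i\int|\mu_W(h_i\cdot\phi\circ f^k)|\,d\hat\mu_i(W),
\]
where $\hat\mu_i$ is the quotient measure on the plaques of the $i$-th box. Average over $k$, and use (\ref{leaf}) together with $\mu(Y^c)\le C/n$. We get $|\Cor_N(\phi,\psi)|\le Cn^{-\beta}$, and we take $n=\lfloor N/2\rfloor$.
\end{proof}

In \cite{G} the logarithm law is derived from a strong Borel--Cantelli property for balls with polynomially decreasing radii. We close by noting that this property, too, follows from accessibility.

\begin{corollary}
In the setting of theorem \ref{thmB}, let $0<\alpha<1/d_*$ and $x_0\in M$, and put $B_n=B(x_0,n^{-\alpha})$. Then for almost every $x$
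\[
\lim_{N\to\infty}\frac{\#\{1\le n\le N:f^nx\in B_n\}}{\sum_{n=1}^N\mu(B_n)}=1 .
\]
\end{corollary}

\begin{proof}
Fix $D\in(d_*,1/\alpha)$ and $\xi>0$. Split the times into the blocks $[(1+\xi)^k,(1+\xi)^{k+1})$. On each block apply theorem \ref{thmB} i) to the largest and to the smallest ball. Since $\alpha D<1$, the exceptional measures are summable in $k$. Within a block the measures of the balls agree up to a factor $1+O(\xi)$. Each late block contributes a fraction $O(\xi)$ of the denominator, which diverges. So the lower and upper limits are almost surely $1+O(\xi)$, and we let $\xi\to0$.
\end{proof}

\end{document}
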